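\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Ob{\mathcal{O}}
\def\E{\mathcal{E}}
\def\db{\bar\partial}
\def\diiv{\operatorname{div}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]

\begin{document}
\title{Null controllability of planar heat equations with H\"older or Dini continuous coefficients.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\rho\,\partial_tu=\diiv(a\nabla u)$ in a planar domain when the conductivity $a(x)$ is rougher than Lipschitz. We prove that it is null controllable, in any time and from any open set, as soon as $a$ is Dini continuous. The density $\rho(x)$ need only be measurable and bounded above and below. This covers every H\"older exponent, whereas in dimension three the statement is false for every exponent below one. The proof differentiates solutions with respect to harmonic coordinates. The resulting gradient solves a first order system, to which we apply a maximum principle with a weight built from the solution. The same estimate gives unique continuation in space for local solutions.
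\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\R^2$ be bounded, open and connected, with boundary of class $C^2$. Let $\Ob\subset\Omega$ be nonempty and open, and let $T>0$. Consider the controlled heat equation
\begin{equation}\label{heat}
\begin{cases}
\rho(x)\partial_tu=\diiv\big(a(x)\nabla u\big)+g1_{\Ob}&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0.
\end{cases}
\end{equation}
The function $\rho$ is measurable and lies between two positive constants. The matrix $a$ is real, symmetric, uniformly elliptic and \emph{Dini continuous}. This means that $|a(x)-a(y)|\le\omega(|x-y|)$ for a bounded nondecreasing $\omega$ with $\int_0^1\omega(r)\,dr/r<\infty$. These assumptions hold throughout.

Equation \eqref{heat} is \emph{null controllable} if every $u_0\in L^2(\Omega)$ can be driven to $u(\cdot,T)=0$ by some $g\in L^2(\Ob\times(0,T))$. This is known for Lipschitz coefficients in all dimensions \cite{BM} and for bounded measurable coefficients in dimension one \cite{AE}. In dimension three and higher it fails for a matrix that is H\"older continuous of every order less than one \cite{Fi}. We settle the remaining case of H\"older coefficients, that of dimension two.

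Our starting point is the compensation phenomenon of Owhadi and Zhang \cite{OZ}: a solution of a divergence form equation gains a derivative when it is expressed in harmonic coordinates. Subsection \ref{s1} puts it in the form we need. Subsection \ref{s2} derives from it a propagation of smallness estimate for weakly coupled elliptic systems, and subsection \ref{s3} applies that estimate to \eqref{heat}.

\subsection{Compensation in harmonic coordinates.}\label{s1}

Identify $\R^2$ with $\C$ and write $\partial,\db$ for the complex derivatives. Write $D_r(z)$ for the open disc of radius $r$ about $z$, $D_r:=D_r(0)$, and
$$\|f\|_{p,Q}:=\Big(\frac1{|Q|}\int_Q|f|^p\Big)^{1/p}.$$
Operators act componentwise on functions $U$ with values in the Euclidean space $\R^N$. \emph{No constant will depend on $N$.} A change of variables $\Psi$ turns $a$ into the conductivity
$$\Psi_*a:=\frac{D\Psi\,a\,{}^tD\Psi}{|\det D\Psi|}\circ\Psi^{-1}.$$

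\begin{Proposition}\label{chart}
Every $x_0\in\overline\Omega$ has a neighborhood in $\overline\Omega$ which is mapped by a bi-Lipschitz map $\Psi$, with $\Psi(x_0)=0$, onto $D_3$ if $x_0\in\Omega$ and onto $D_3\cap\{\Im z\ge0\}$ if $x_0\in\partial\Omega$, so that the following holds. The conductivity $\gamma:=\Psi_*a$ is scalar. Extend it evenly to $D_3$ in the second case. Then there is $F=(F_1,F_2)\in C^1(D_3;\R^2)$ with
\begin{equation}\label{F}
\diiv(\gamma\nabla F)=0,\qquad|\nabla F-I|\le\tfrac1{100},\qquad
\inf_{c\in\R^{2\times2}}\|\nabla F-c\|_{8,D_r(z)}\le\eta(r)
\end{equation}
for $z\in D_2$ and $r\le1$. Here $\eta$ is nondecreasing, bounds the modulus of continuity of $\gamma$, and satisfies
\begin{equation}\label{eta}
\eta(r)\ge r^{1/2},\qquad\int_0^1\eta(r)\frac{dr}r<\infty.
\end{equation}
If $a\in C^\alpha(\overline\Omega)$ with $0<\alpha\le1/2$, one can take $\eta(r)=Cr^\alpha$.
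\end{Proposition}

We call $(\gamma,F)$ a \emph{chart}. If $D_{3r}(z)\subset D_2$, the rescaled pair $\big(\gamma(z+r\,\cdot),\,r^{-1}F(z+r\,\cdot)\big)$ has the same properties with the same $\eta$, and we also call it a chart. Fix finitely many maps $\Psi$ such that the sets $\Psi^{-1}(D_1)$ cover $\overline\Omega$, and fix one function $\eta$ that works for all of them.

\begin{Theorem}\label{comp}
Let $(\gamma,F)$ be a chart. Let $U\in H^1(D_2;\R^N)$ and assume that $G:=\diiv(\gamma\nabla U)$ is locally bounded. Define $P=(p,q)$, the gradient of $U$ in harmonic coordinates, by
$$\nabla U=p\,\nabla F_1+q\,\nabla F_2.$$
Then $P\in W^{1,8}_{loc}(D_2)$ and
\begin{equation}\label{first}
\db p+m\,\db q=\frac{G}{4\gamma\,\partial F_1},\qquad m:=\frac{\partial F_2}{\partial F_1}.
\end{equation}
Moreover, if $B:=D_{2r}(z)\subset D_2$,
\begin{align}
\|\nabla P\|_{8,D_r(z)}&\le C\big(r^{-1}\sup_B|P|+\sup_B|G|\big),\label{cz}\\
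|P(z)|&\le C\big(r^{-1}\sup_B|U|+r\sup_B|G|\big).\label{grad}
\end{align}
\end{Theorem}

\begin{Remark}
The constant $C$ depends only on $\eta$ and on the upper and lower bounds of $\gamma$. The theorem is a local version of the compensation theorems of \cite{OZ}, and we claim no novelty for it. The Euclidean gradient $\nabla U$ is in general merely continuous.
\end{Remark}

\subsection{Propagation of smallness.}\label{s2}

Consider the following condition on two positive numbers $\lambda$ and $\tau$:
\begin{equation}\label{adm}
\tau\ge\tau_0\qquad\text{and}\qquad\lambda\,\eta(1/\tau)\le\epsilon\,\tau.
\end{equation}
It is preserved when $\tau$ increases.

\begin{Theorem}\label{three}
Let $(\gamma,F)$ be a chart. There exist $\epsilon\in(0,1)$ and $\tau_0\ge1$ such that, if \eqref{adm} holds and $U\in H^1(D_2;\R^N)$ satisfies $|\diiv(\gamma\nabla U)|\le\lambda|U|$, then
\begin{equation}\label{3b}
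\|U\|_{L^2(D_{1/2})}\le e^{2\tau}\|U\|_{L^2(D_{2/5})}+e^{-\tau/3}\|U\|_{L^2(D_2)}.
\end{equation}
\end{Theorem}

\begin{Theorem}\label{global}
There exist $\epsilon,\tau_0,C>0$ such that, if \eqref{adm} holds and $U\in H^1_0(\Omega;\R^N)$ satisfies $|\diiv(a\nabla U)|\le\lambda|U|$, then
\begin{equation}\label{gl}
\|U\|_{L^2(\Omega)}\le e^{C\tau}\|U\|_{L^2(\Ob)}.
\end{equation}
\end{Theorem}

\begin{Remark}
In Theorem \ref{three} the constants depend only on $\eta$ and the bounds of $\gamma$. In Theorem \ref{global} they depend on $\Omega$, $\Ob$ and $a$. If $a\in C^\alpha$ with $\alpha\le1/2$, the factor in \eqref{gl} is $\exp\big(C(1+\lambda^{1/(1+\alpha)})\big)$. What matters for control is that the power of $\lambda$ is less than one for every $\alpha>0$.
\end{Remark}

\subsection{Control and unique continuation.}\label{s3}

\begin{Theorem}\label{main}
For every $T>0$ there is a constant $C_T$ such that for each $u_0\in L^2(\Omega)$ there is a control $g$ with
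$$\|g\|_{L^2(\Ob\times(0,T))}\le C_T\|u_0\|_{L^2(\Omega)}$$
for which the solution of \eqref{heat} satisfies $u(\cdot,T)=0$.
\end{Theorem}

\begin{Remark}
If $a\in C^\alpha$ with $0<\alpha\le1/2$ and $T\le1$, one can take $C_T=\exp(CT^{-1/\alpha})$, where $C$ depends on $\Omega$, $\Ob$, $a$ and the bounds of $\rho$.
\end{Remark}

The next theorem involves no boundary condition.

\begin{Theorem}\label{ucp}
Let $u\in L^2_{loc}(0,T;H^1_{loc}(\Omega))$ be a weak solution of $\rho\,\partial_tu=\diiv(a\nabla u)$. If $u=0$ in $\Ob\times(0,T)$, then $u=0$ in $\Omega\times(0,T)$.
\end{Theorem}

\subsection{Literature and further remarks.}

For smooth coefficients, null controllability is due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}. Burq and Moyano \cite{BM} treat Lipschitz coefficients, and they allow control sets of positive measure, which we do not consider. Le Rousseau and Robbiano \cite{LRR} treat coefficients that are smooth on both sides of a smooth interface. In dimension one, Alessandrini and Escauriaza \cite{AE} remove all regularity assumptions by quasiconformal methods. The question of rough coefficients is discussed in the survey \cite{Zu}. To our knowledge Theorems \ref{main} and \ref{ucp} are new even for scalar $a\in C^\alpha$ with small $\alpha$ and $\rho=1$.

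The obstruction in higher dimensions goes back to Pli\'s \cite{Pl} and K. Miller \cite{Mi}. Filonov \cite{Fi} built a compactly supported eigenfunction $\varphi$ for a matrix that belongs to every $C^\alpha$, $\alpha<1$. The solution $e^{-\lambda t}\varphi$ cannot be seen from an open set disjoint from its support, so both Theorems \ref{main} and \ref{ucp} fail in dimension three.

In the plane, a single real elliptic equation has the unique continuation property even with measurable coefficients (see \cite{Al} and its references). This gives information on one eigenfunction at a time. Null controllability needs estimates on sums of eigenfunctions, and the usual device of adding a variable leads to a three-dimensional equation. We stay in the plane and use a system instead. The price is that the topological arguments available for a real scalar solution no longer apply directly. Meshkov's examples \cite{Me} show that systems behave differently even for the Laplacian. The exponent $2/3$ that we obtain for $\alpha=1/2$ is the one found in his work.

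Our substitute for those arguments is Lemma \ref{ineq}. The variation of $m$ in \eqref{first} produces errors that are too large to be treated as lower order terms. However, they act on all components of the solution by the same real linear operations. We therefore measure the solution by a function whose Levi form vanishes on the complex span of the real and imaginary parts of its argument. This function is the logarithm of the Lie norm, which is classical in pluripotential theory (compare \cite{Lu}). The main error then appears as a divergence and can be absorbed in the weight.

The passage from low frequencies to null controllability is the Lebeau--Robbiano strategy, in the telescoping form of L. Miller \cite{LM}. The kernel used for Theorem \ref{ucp} is the standard one from the Denjoy--Carleman theory \cite[Section 1.3]{Ho}.

We do not settle the case where $a$ is merely continuous or merely measurable. The Dini condition is used twice: it makes the harmonic coordinates bi-Lipschitz, and it makes the sum of the control times finite. We do not know whether it can be removed.

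\section{Proofs}

\subsection{Compensation.}

\begin{proof}[Proof of Proposition \ref{chart}]
We use the following known estimate \cite{DK,DEK}. Let $B$ be the unit disc or its upper half, let $b$ be uniformly elliptic and Dini continuous on $B$, and let $f$ be a vector field with Dini modulus $\omega_f$. If $w\in H^1_0(B)$ solves $\diiv(b\nabla w)=\diiv f$, then $w$ is $C^1$ on the closure of $\frac12B$ and
$$\sup_{\frac12B}|\nabla w|\le C\Big(\|\nabla w\|_{L^2(B)}+\int_0^2\omega_f(r)\frac{dr}r\Big),$$
where $C$ depends on the ellipticity and the modulus of $b$.

Assume $b(0)=I$ and let $e$ be a unit vector. Apply the estimate to $b(r\,\cdot)$ and $f=(I-b(r\,\cdot))e$. The right side tends to $0$ with $r$. Hence, in a small disc or half disc about $0$, there is a $C^1$ solution $\xi$ of $\diiv(b\nabla\xi)=0$ whose gradient is as close to $e$ as we wish. In the half disc, $\xi=e\cdot x$ on the flat part of the boundary.

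Write $b:=a/\sqrt{\det a}$. After flattening the boundary and making a linear change of variables, we may assume $x_0=0$ and $b(0)=I$. Take the solution $\xi$ associated with $e=e_2$. Define $\xi^*$ by $\xi^*(0)=0$ and $\nabla\xi^*=-Jb\nabla\xi$, where $J$ is the rotation by $\pi/2$. The map $\Psi:=(\xi^*,\xi-\xi(0))$ is $C^1$-close to the identity, so it is bi-Lipschitz. In the boundary case it maps the flat boundary into the real axis. Since $bJb=J$,
$$b\nabla\xi^*\cdot\nabla\xi=0,\qquad b\nabla\xi^*\cdot\nabla\xi^*=b\nabla\xi\cdot\nabla\xi=\det D\Psi.$$
Thus $\Psi_*b=I$ and $\Psi_*a=\gamma:=\sqrt{\det a}\circ\Psi^{-1}$. This function and its even extension are Dini continuous.

Next apply the same construction to the conductivity $\gamma/\gamma(0)$ in a full disc, with $e=e_1$ and $e=e_2$. After a dilation this gives $F$ on $D_3$ with the first two properties in \eqref{F}.

The third property follows from Campanato's iteration. Let $\omega_1$ be the modulus of $\gamma$, and write $\Theta(r)$ for the infimum in \eqref{F}. Let $w\in W^{1,8}_0(D_r(z))$ solve
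$$\gamma(z)\Delta w=\diiv\big((\gamma(z)-\gamma)\nabla F\big).$$
Then $\|\nabla w\|_{8,D_r(z)}\le C\omega_1(r)$ and $F-w$ is harmonic. Hence $\Theta(\vartheta r)\le C\vartheta\,\Theta(r)+C_\vartheta\,\omega_1(r)$ for $\vartheta\le1/2$. Fix $\vartheta$ with $C\vartheta\le\vartheta^{3/4}$ and iterate. We obtain $\Theta\le\eta$ with
$$\eta(r):=C\Big(r^{1/2}+\sum_{k\ge0}\vartheta^{3k/4}\,\omega_1(\vartheta^{-k-1}r)\Big).$$
This function is nondecreasing. It satisfies \eqref{eta} because $\int_0^1\omega_1(\vartheta^{-k-1}r)\,dr/r\le C(k+1)$. If $\omega_1(r)\le Cr^\alpha$ with $\alpha\le1/2$, it is at most $Cr^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Assume first that $N=1$. The function $\hat U:=U\circ F^{-1}$ is continuous and solves $\diiv(Q\nabla\hat U)=\hat G$, where $Q:=F_*\gamma$ and $\hat G:=(G/\det\nabla F)\circ F^{-1}$. The matrix $Q$ is uniformly elliptic, and by \eqref{F} its modulus of continuity is controlled by $\eta$. The coordinate functions solve the homogeneous equation, so $Q$ is divergence free. Therefore $\diiv(Q\nabla w)=Q:D^2w$ for $w\in W^{2,8}_{loc}$.

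In a small disc, solve $Q:D^2w=\hat G$ with $w=\hat U$ on the boundary. By \cite[Corollary 9.18]{GT} there is a solution in $W^{2,8}_{loc}$ that is continuous up to the boundary. By the maximum principle for the divergence form equation, $w=\hat U$. Hence $P=(\nabla\hat U)\circ F\in W^{1,8}_{loc}$.

The interior $W^{2,8}$ estimate \cite[Theorem 9.11]{GT} and Morrey's inequality give \eqref{grad}. The same estimate, applied to $\hat U$ minus its mean and combined with Poincar\'e's inequality, gives
\begin{equation}\label{cz8}
\|\nabla P\|_{8,D_r(z)}\le C\big(r^{-1}\|P\|_{8,B}+\|G\|_{8,B}\big).
\end{equation}
Taking the curl of $\nabla U$ and the divergence of $\gamma\nabla U$, we get
$$\nabla p\wedge\nabla F_1+\nabla q\wedge\nabla F_2=0,\qquad
\nabla p\cdot\nabla F_1+\nabla q\cdot\nabla F_2=G/\gamma.$$
These are the imaginary and real parts of $4(\partial F_1\,\db p+\partial F_2\,\db q)=G/\gamma$, which is \eqref{first}.

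For general $N$, apply \eqref{grad} to $e\cdot U$ with $|e|=1$. Apply \eqref{cz8} to $c\cdot U$, where $c$ is a standard Gaussian vector in $\R^N$, raise it to the eighth power and take expectations. This gives \eqref{grad} and \eqref{cz} with constants independent of $N$.
\end{proof}

\subsection{Propagation of smallness.}

\subsubsection{A differential inequality.}

For $Z\in\C^n$, $n\ge2$, write $Z\cdot Z:=\sum Z_j^2$ and
$$d(Z):=\big(|Z|^4-|Z\cdot Z|^2\big)^{1/2},\qquad\Phi(Z):=\tfrac12\log\big(|Z|^2+d(Z)\big).$$
Let $s_1\ge s_2$ be the singular values of the real $n\times2$ matrix $(\Re Z,\Im Z)$. Then $d=2s_1s_2$ and $e^\Phi=s_1+s_2$. So $e^\Phi$ is a norm and lies between $|Z|$ and $\sqrt2|Z|$. On the set $\{d>0\}$ the function $\Phi$ is smooth and $|\nabla\Phi|\le\sqrt2/|Z|$.

For $\xi\in\C^n$, write $\xi^\perp$ for its component orthogonal to the complex span of $\Re Z$ and $\Im Z$. This projection commutes with complex conjugation. Subscripts on $\Phi$ denote derivatives in $Z_j$ and $\bar Z_j$.

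\begin{Lemma}\label{levi}
Let $Z$ be a $W^{1,8}_{loc}$ map from a planar open set to $\{d>0\}$. Write $X:=\sum_j\Phi_j(Z)\,\db Z_j$. Then, in the sense of distributions,
\begin{equation}\label{id}
\partial\db\,\Phi(Z)=2\Re\partial X+\frac{|(\partial Z)^\perp|^2-|(\db Z)^\perp|^2}{2d(Z)}.
\end{equation}
\end{Lemma}

\begin{proof}
Write $\mathcal L(\xi):=\sum\Phi_{j\bar k}\xi_j\bar\xi_k$. We first show that $\mathcal L(\xi)=|\xi^\perp|^2/(2d)$. The claim is invariant under real orthogonal maps and under multiplication by $e^{it}$, so we may assume $Z=(s_1,is_2,0,\dots,0)$.

Near this point, on $\C^2\times\{0\}$, we have $\Phi=\log|Z_1-iZ_2|$, which is pluriharmonic. Since $\Phi$ is even in the last $n-2$ variables, $\mathcal L$ has no terms mixing them with the first two. Finally, let $\xi\in\{0\}\times\C^{n-2}$. Then $|Z+\xi|^2=s_1^2+s_2^2+|\xi|^2$ and $(Z+\xi)\cdot(Z+\xi)=s_1^2-s_2^2+\xi\cdot\xi$. Expanding, we find for some real $c$
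$$\Phi(Z+\xi)=\Phi(Z)+\frac{|\xi|^2}{4s_1s_2}+c\Re(\xi\cdot\xi)+O(|\xi|^4).$$
This proves the claim.

For a smooth map $Z$, write $H:=\sum\Phi_j\,\partial\db Z_j+\sum\Phi_{jk}\,\partial Z_j\,\db Z_k$. The chain rule gives
$$\partial\db\,\Phi(Z)=2\Re H+\mathcal L(\partial Z)+\mathcal L(\db Z),\qquad\partial X=H+\mathcal L(\db Z),$$
and \eqref{id} follows. In general, mollify $Z$. The approximations converge locally uniformly and in $W^{1,8}_{loc}$.
\end{proof}

Let $U,G,P$ be as in Theorem \ref{comp}. Let $\tau$ be large, and let $m_\tau$ be the convolution of $m$ with a standard mollifier supported in $D_{1/(2\tau)}$. By \eqref{F},
\begin{equation}\label{m1}
|m+i|\le\tfrac18,\qquad|m_\tau+i|\le\tfrac18,
\end{equation}
and for every disc $B\subset D_{3/2}$ of radius $1/(2\tau)$,
\begin{equation}\label{m2}
\|m-m_\tau\|_{8,B}+\tau^{-1}\sup_B|\nabla m_\tau|\le C\eta(1/\tau).
\end{equation}
For $\delta\in(0,1]$ write
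$$W:=p+m_\tau q,\qquad Z:=(W,\,i\delta W)\in\C^{2N},\qquad\ell:=\Phi(Z).$$
The second half of $Z$ keeps it away from the set $\{d=0\}$. Indeed $|Z|^2=(1+\delta^2)|W|^2$ and $Z\cdot Z=(1-\delta^2)W\cdot W$. Together with \eqref{m1} this gives
\begin{equation}\label{size}
d(Z)\ge2\delta|W|^2,\qquad\tfrac78|P|\le|W|\le\tfrac98|P|,\qquad\tfrac12|P|\le e^\ell\le3|P|.
\end{equation}

\begin{Lemma}\label{ineq}
Write $Y:=|m-m_\tau||\nabla P|+|\nabla m_\tau||P|$. On $D_{3/2}\cap\{P\ne0\}$ we have
$$\partial\db\,\ell\ge2\Re\partial X-\E,$$
where
\begin{equation}\label{XE}
|X|\le C\frac{|G|+Y}{|P|},\qquad\E:=C\,\frac{\delta^{-1}|G|^2+\delta Y^2}{|P|^2},
\end{equation}
and $C$ depends only on the bounds of $\gamma$.
\end{Lemma}

\begin{proof}
Write $f$ for the right side of \eqref{first}, so that $|f|\le C|G|$. Then
\begin{equation}\label{W}
\db W=(m_\tau-m)\db q+q\,\db m_\tau+f.
\end{equation}
Hence $|\db Z|\le C(|G|+Y)$, which gives the bound on $X$.

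Write $q':=\Re W/\Im m_\tau$ and $\tilde q:=\Im Z/\Im m_\tau=(q,\delta q')$. Define $R$ by
\begin{equation}\label{Z}
\db Z=(m_\tau-m)\db\tilde q+\tilde q\,\db m_\tau+R.
\end{equation}
By \eqref{W}, the first half of $R$ is $f$. Its second half is
$$\delta\big(i\db W-(m_\tau-m)\db q'-q'\db m_\tau\big).$$
Since $|\nabla q'|\le C(|\nabla P|+|\nabla m_\tau||P|)$, we obtain $|R|\le C(|G|+\delta Y)$.

Now project \eqref{Z}. We have $\tilde q^\perp=0$ and
$$(\db\tilde q)^\perp=\frac{(\db Z)^\perp-\overline{(\partial Z)^\perp}}{2i\Im m_\tau}.$$
By \eqref{m1}, $|m-m_\tau|\le1/4$ and $|\Im m_\tau|\ge1/2$. Therefore
$$|(\db Z)^\perp|\le\tfrac14\big(|(\db Z)^\perp|+|(\partial Z)^\perp|\big)+|R|.$$
It follows that $|(\db Z)^\perp|^2\le|(\partial Z)^\perp|^2+4|R|^2$. Insert this in \eqref{id} and use \eqref{size}.
\end{proof}

\subsubsection{Proof of Theorem \ref{three}.}

In this proof we write $\eta:=\eta(1/\tau)$. By \eqref{eta} and \eqref{adm}, $\eta^2\tau\ge1$ and $\lambda\le\tau^2$. The standard local bound for $e\cdot U$, $|e|=1$, gives
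\begin{equation}\label{sup}
|U(z)|\le C\big(\tau\|U\|_{L^2(D_{1/\tau}(z))}+\tau^{-1}\|G\|_{L^2(D_{1/\tau}(z))}\big)\le C\tau\|U\|_{L^2(D_{1/\tau}(z))}.
\end{equation}
The same bound in smaller discs shows that $U$ and $G$ are locally bounded in $D_2$, so Theorem \ref{comp} applies. Choose
$$\delta:=\frac{\epsilon}{\eta^2\tau}\le1.$$
We use two constants $\kappa\in(0,1/4)$ and $K>1$. They are fixed in Step 3, independently of $\epsilon$ and $\tau_0$.

\paragraph{Step 1: the weight.}
Tile the plane with closed squares of side $\kappa/\tau$. Call a square $Q\subset D_1$ \emph{good} if
$$P\ne0\ \text{ and }\ \tau|U|\le K|P|\ \text{ on }Q,\qquad\big\||\nabla P|/|P|\big\|_{8,Q}\le K\tau.$$
In this step $C_*$ denotes constants that may depend on $\kappa$ and $K$. On a good square,
$$|G|/|P|\le K\lambda/\tau\le K\epsilon/\eta\le K\eta\tau,$$
and $\|Y/|P|\|_{4,Q}\le C_*\eta\tau$ by \eqref{m2} and H\"older's inequality. Hence \eqref{XE} gives
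\begin{equation}\label{loc}
\|X\|_{4,Q}\le C_*\eta\tau,\qquad
\|\E\|_{2,Q}\le C_*\big(\delta^{-1}\epsilon^2\eta^{-2}+\delta\eta^2\tau^2\big)=2C_*\epsilon\tau.
\end{equation}
Let $X_0$ and $\E_0$ be equal to $X$ and $\E$ on the good squares and to $0$ elsewhere. Write
$$\psi:=\frac2\pi\Big(\Re\big(\tfrac1z*X_0\big)-\log|z|*\E_0\Big).$$
This function is continuous, and $\partial\db\psi=2\Re\partial X_0-\E_0$.

Let $z,z'\in\overline{D_1}$ with $|z-z'|\le1/\tau$. Split the integrals defining $\psi(z)-\psi(z')$ at $|\zeta-z|=3/\tau$. By H\"older's inequality and \eqref{loc}, the near parts are at most $C_*\eta$ and $C_*\epsilon/\tau$. In the far parts, the differences of the two kernels are at most $C\tau^{-1}|\zeta-z|^{-2}$ and $C\tau^{-1}|\zeta-z|^{-1}$. Summing over the squares, we bound these parts by $C_*\eta\log\tau$ and $C_*\epsilon$.

Since $\eta(\cdot)$ is nondecreasing,
$$\eta(1/\tau)\log\tau\le2\int_0^{\tau^{-1/2}}\eta(r)\frac{dr}r\longrightarrow0\qquad(\tau\to\infty).$$
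So for $\epsilon$ small and $\tau_0$ large, dividing a segment into pieces of length at most $1/\tau$ gives
\begin{equation}\label{psi}
|\psi(z)-\psi(z')|\le\tfrac1{100}\big(1+\tau|z-z'|\big)\qquad\text{for all }z,z'\in\overline{D_1}.
\end{equation}
Our weight is $\phi:=\tau\log|z|+\psi$, on the annulus $A:=\{1/4\le|z|\le1\}$. By Lemma \ref{ineq}, $\ell-\phi$ is subharmonic in the interior of the union of the good squares, away from the origin. From now on we use only this fact and \eqref{psi}.

\paragraph{Step 2: a bound on $U$.}
Write $A_0:=\{1/4\le|z|\le1/3\}\cup\{9/10\le|z|\le1\}$ and
$$M:=\max_Ae^{\ell-\phi},\qquad M_0:=\max_{A_0}e^{-\phi}\big(|P|+\tau|U|\big).$$
Here $e^\ell$ is continuous and vanishes where $P$ does. Let $z\in A$, and let $z'$ lie on the radial segment joining $z$ to the inner circle. By \eqref{psi},
$$\phi(z')\le\phi(z)+1-\tfrac12\tau|z-z'|.$$
Integrate $|\nabla U|\le2|P|\le4Me^\phi$ along this segment. We obtain
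\begin{equation}\label{hardy}
\tau|U|\le(3M_0+24M)\,e^\phi\qquad\text{on }A.
\end{equation}

\paragraph{Step 3: the maximum principle.}
We claim that $M\le3M_0$. Assume the contrary, and let $z_0$ be any point where $e^{\ell-\phi}=M$. By \eqref{size}, $z_0\notin A_0$, so $D_{2/\tau}(z_0)\subset A$. On this disc $\phi\le\phi(z_0)+9$. Moreover $Me^{\phi(z_0)}\le3|P(z_0)|$. Thus \eqref{size} and \eqref{hardy} give
$$|P|+\tau|U|\le C_0|P(z_0)|\qquad\text{on }D_{2/\tau}(z_0),$$
where $C_0$ is an absolute constant. On the same disc $|G|\le\tau^2|U|\le C_0\tau|P(z_0)|$. By \eqref{cz},
$$\|\nabla P\|_{8,D_{1/\tau}(z_0)}\le C\tau|P(z_0)|,$$
and Morrey's inequality gives
$$|P(z)-P(z_0)|\le C\big(\tau|z-z_0|\big)^{3/4}|P(z_0)|\qquad\text{on }D_{1/\tau}(z_0).$$
These constants do not depend on $\kappa$, $K$ or $\epsilon$. Fix $\kappa$ so small that $|P|\ge\frac12|P(z_0)|$ on every square containing $z_0$. Then fix $K$ so large that the bounds above make all these squares good.

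It follows that $\ell-\phi$ is subharmonic near $z_0$, where it attains its maximum. It is therefore constant near $z_0$. So the set of maximum points is open and closed in $A$, and hence equal to $A$. This is impossible, since that set does not meet $A_0$. The claim is proved.

\paragraph{Step 4: conclusion.}
By \eqref{hardy} and Step 3, $\tau|U|\le75M_0e^\phi$ on $A$. Write $S(r):=\sup_{D_r}(|P|+\tau|U|)$. Use \eqref{psi} and the inequalities $\log2+0.02<1$ and $\log(5/9)+0.02<-1/2$. We get
$$\tau\sup_{D_{1/2}}|U|\le C\big(e^\tau S(1/3)+e^{-\tau/2}S(1)\big).$$
By \eqref{grad} and \eqref{sup}, $S(1/3)\le C\tau^2\|U\|_{L^2(D_{2/5})}$ and $S(1)\le C\tau^2\|U\|_{L^2(D_2)}$. Increasing $\tau_0$ gives \eqref{3b}.\qed

\subsubsection{Proof of Theorem \ref{global}.}

Transport $U$ to each of the fixed charts, and extend it oddly in the boundary charts. The resulting function, still written $U$, satisfies $|\diiv(\gamma\nabla U)|\le C\lambda|U|$ in $D_3$. If $\epsilon$ is small and $\tau_0$ is large, Theorem \ref{three} applies in all these charts and their rescalings, with $\tau$ replaced by $k\tau$ for any $k\ge1$.

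Say that an open set $V$, in $\Omega$ or in a chart, is \emph{observed} if for every $b>0$ there is $b'$ such that
$$\|U\|_{L^2(V)}\le e^{b'\tau}\|U\|_{L^2(\Ob)}+e^{-b\tau}\|U\|_{L^2(\Omega)}$$
for all $U,\lambda,\tau$ as in the statement. The set $\Ob$ is observed. So are open subsets and finite unions of observed sets.

Assume that $D_{2r/5}(z)$ is observed and $D_{3r}(z)\subset D_2$. By \eqref{3b},
$$\|U\|_{L^2(D_{r/2}(z))}\le e^{2k\tau}\|U\|_{L^2(D_{2r/5}(z))}+Ce^{-k\tau/3}\|U\|_{L^2(\Omega)}.$$
Given $b$, first choose $k$ large, then apply the hypothesis with an exponent much larger than $2k+b$. This shows that $D_{r/2}(z)$ is observed. In particular $D_{2r/5}(z')$ is observed whenever $|z-z'|\le r/10$.

By a finite chain of such discs, $D_1$ is observed as soon as one of its nonempty open subsets is. Since $\Omega$ is connected and covered by finitely many sets $\Psi^{-1}(D_1)$, the set $\Omega$ is observed. Take $b=1$ and absorb the last term.\qed

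\subsection{The heat equation.}

\subsubsection{Null controllability.}

Write $L:=-\rho^{-1}\diiv(a\nabla\,\cdot)$ with Dirichlet conditions. This operator is positive and self-adjoint on $L^2(\Omega,\rho\,dx)$, with compact resolvent. Write $\|\cdot\|$ for the norm of that space and $\|f\|_{\Ob}:=\|f1_{\Ob}\|$. Write $E_\Lambda$ for the span of the eigenfunctions with eigenvalue at most $\Lambda$.

Take $\epsilon$ from Theorem \ref{global}, fix $c\in(0,1)$ with $2c\|\rho\|_\infty\le\epsilon$, and write
$$\Lambda(\tau):=\frac{c\,\tau}{\eta(1/\tau)},\qquad s(\tau):=\frac\tau{\Lambda(\tau)}=\frac{\eta(1/\tau)}c.$$

\begin{Lemma}\label{low}
There is $C_1$ such that for all large $\tau$ and all $f\in E_{\Lambda(\tau)}$,
$$\|f\|\le e^{C_1\tau}\Big(\int_0^1\big\|e^{-ts(\tau)L}f\big\|_{\Ob}^2\,dt\Big)^{1/2}.$$
\end{Lemma}

\begin{proof}
Write $\Lambda,s$ for $\Lambda(\tau),s(\tau)$, and assume $\|f\|=1$. The function
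$$U:=\big((2\Lambda)^{-k}L^kf\big)_{k\ge0}$$
takes its values in a finite dimensional subspace of $\ell^2$, because $f$ is a finite sum of eigenfunctions. It satisfies $|LU|\le2\Lambda|U|$ pointwise. Theorem \ref{global} with $\lambda=2\Lambda\|\rho\|_\infty$ gives
$$1\le e^{C\tau}\sum_{k\ge0}2^{-k}\Lambda^{-k}\|L^kf\|_{\Ob}.$$
Since $\Lambda^{-k}\|L^kf\|\le1$, the terms with $k>2C\tau+2$ contribute at most $1/2$ to the right side. Hence, for a constant $C'\ge1$, there is $k_0\le C'\tau$ with $\Lambda^{-k_0}\|L^{k_0}f\|_{\Ob}\ge e^{-C'\tau}$.

Expand $v(t):=1_{\Ob}e^{-tsL}f=\sum_kv_kt^k$. Since $s\Lambda=\tau$,
$$\|v_k\|\le\frac{\tau^k}{k!}\quad\text{for all }k,\qquad
\|v_{k_0}\|\ge e^{-C'\tau}\frac{\tau^{k_0}}{k_0!}\ge e^{-C''\tau}.$$
The coefficients of a polynomial of degree $n\ge1$ with values in a Hilbert space are at most $C_2^n$ times its $L^2(0,1)$ norm, where $C_2$ is absolute. (Expand it in Legendre polynomials.) For $n\ge\tau$ we also have $\sum_{k>n}\tau^k/k!\le(e\tau/n)^n$. So for $n\ge C'\tau$,
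$$\|v\|_{L^2(0,1)}\ge C_2^{-n}e^{-C''\tau}-(e\tau/n)^n.$$
Take $n=\lceil b\tau\rceil$ with $b$ a large constant. The second term is then at most half the first, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u(t):=e^{-tL}u_0$ and $I:=\big(\int_0^T\|u(t)\|_{\Ob}^2\,dt\big)^{1/2}$. By the standard duality between control and observation, it suffices to prove that $\|u(T)\|\le C_TI$.

Write $C_3:=C_1+1$ and $b:=5C_3$. Let $\tau$ be large, write $s:=s(\tau)$, and let $[t,t+(b+1)s]\subset[0,T]$. Decompose $u(t+bs)=f+w$, with $f\in E_{\Lambda(\tau)}$ and $w$ orthogonal to that space. Then $\|w\|\le e^{-b\tau}\|u(t)\|$. Lemma \ref{low} gives
$$\|f\|\le e^{C_1\tau}\big(s^{-1/2}I+\|w\|\big).$$
Since $s\ge\tau^{-1/2}$ and $\|u(t+(b+1)s)\|\le\|f\|+\|w\|$, we obtain
\begin{equation}\label{step}
\|u(t+(b+1)s)\|\le e^{C_3\tau}I+e^{-4C_3\tau}\|u(t)\|.
\end{equation}

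Write $\tau_j:=2^{j-1}\tau_1$ for $j\ge1$. By \eqref{eta}, we can choose $\tau_1$ so large that
$$(b+1)\sum_{j\ge1}s(\tau_j)\le C\int_0^{2/\tau_1}\eta(r)\frac{dr}r\le T.$$
Write $t_1:=T$ and $t_{j+1}:=t_j-(b+1)s(\tau_j)$. By \eqref{step},
$$e^{-2C_3\tau_j}\|u(t_j)\|\le e^{-C_3\tau_j}I+e^{-2C_3\tau_{j+1}}\|u(t_{j+1})\|.$$
Sum over $j$ and use $\|u(t_j)\|\le\|u_0\|$. This gives $\|u(T)\|\le Ce^{2C_3\tau_1}I$. When $\eta(r)=Cr^\alpha$ and $T\le1$ we may take $\tau_1=CT^{-1/\alpha}$, which gives the stated cost.
\end{proof}

\subsubsection{Unique continuation.}

\begin{proof}[Proof of Theorem \ref{ucp}]
The coefficients do not depend on time. After a convolution in time we may therefore assume that $u$ is smooth in $t$ with values in $H^1_{loc}$. By elliptic regularity it is then locally bounded.

Consider a chart whose closure lies inside $\Omega$. There the equation reads $\tilde\rho\,\partial_tu=\diiv(\gamma\nabla u)$ with $\tilde\rho(z)$ bounded. By a chain of discs, it suffices to show that if $u=0$ on $D_{2/5}\times(0,T)$, then $u=0$ on $D_{1/2}\times(0,T)$.

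Fix $t_0\in(0,T)$, and let $M$ bound $|u|$ on $D_2\times[t_0/2,t_0]$. Take $\eta$ and $\epsilon$ from this chart and Theorem \ref{three}. Write
$$\tau_j:=2^j,\qquad n_j:=3\tau_j,\qquad\Lambda_j:=\frac{\epsilon\,\tau_j}{\|\tilde\rho\|_\infty\,\eta(1/\tau_j)}.$$
Let $\chi$ be the convolution, over all $j\ge j_0$, of $n_j$ copies of the uniform probability measure on $[0,2e/\Lambda_j]$. It is a probability measure supported in $[0,\sigma]$, where
$$\sigma=C\sum_{j\ge j_0}\eta(2^{-j}).$$
By \eqref{eta}, $\sigma\to0$ as $j_0\to\infty$. Take $j_0$ with $\sigma<t_0/2$, and let $v:=u*\chi$, the convolution being in time.

The derivative of a factor of index $j$ has total variation $\Lambda_j/e$. Put one derivative on each of $k$ such factors. This gives, on $D_2$,
$$|\partial_t^kv(\cdot,t_0)|\le M(\Lambda_j/e)^k\qquad\text{for }0\le k\le n_j.$$
Fix $j\ge j_0$, drop the index, and define at time $t_0$
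$$U:=\big(v,\ \Lambda^{-1}\partial_tv,\ \dots,\ \Lambda^{1-n}\partial_t^{n-1}v,\ Me^{-n}\big).$$
The last component is constant and dominates $\Lambda^{-n}\partial_t^nv$. Hence
$$|\diiv(\gamma\nabla U)|\le\|\tilde\rho\|_\infty\Lambda|U|.$$
Moreover $|U|\le2M$ on $D_2$, and $|U|=Me^{-3\tau}$ on $D_{2/5}$. For $j$ large, Theorem \ref{three} gives
$$\|v(\cdot,t_0)\|_{L^2(D_{1/2})}\le CM\big(e^{-\tau_j}+e^{-\tau_j/3}\big).$$
Letting $j\to\infty$ shows that $v(\cdot,t_0)=0$ on $D_{1/2}$. Letting $j_0\to\infty$ shows that $u(\cdot,t_0)=0$ there.
\end{proof}

\end{document}
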